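\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\dd}{\mathrm d}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Graph Cocycles and the Quantization\\ of $C^\infty$ Poisson Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
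The degree zero cocycles of Kontsevich's graph complex deform all Poisson structures at once, and they measure how deformation quantization depends on a Drinfeld associator. Is there a smooth Poisson manifold on which one of these deformations is nontrivial? We prove that there is none. For every $C^\infty$ Poisson structure, with no assumption of regularity or analyticity, each graph deformation is the Lie derivative along a globally defined smooth vector field. It follows that the Grothendieck--Teichm\"uller group acts trivially on the gauge classes of formal Poisson structures on every manifold, and that all stable formality morphisms produce equivalent star products on $C^\infty(\mathbb R^d)$. The proof uses families of curved $L_\infty$ structures to construct canonical primitives over non-Archimedean fields. These depend continuously on the Poisson structure, even where its rank jumps, and this allows us to glue approximate primitives over all scales.

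\medskip\noindent
\emph{2020 Mathematics Subject Classification:} 53D17; 53D55; 18G85
\end{abstract}

\section{Introduction}

Given a Poisson manifold $(M,\pi)$, the infinitesimal deformations of $\pi$, taken modulo those induced by vector fields, form the second cohomology of the complex $(\Gamma(\wedge^\bullet T_M),[\pi,-])$. Kontsevich~\cite{K97} found deformations that exist for every $\pi$. Each degree zero cocycle $\gamma$ of his graph complex gives a bivector $\gamma(\pi)$, a differential polynomial in $\pi$, with $[\pi,\gamma(\pi)]=0$. The first example is the tetrahedron. Willwacher~\cite{Wil} identified the graph cohomology in degree zero with the Grothendieck--Teichm\"uller Lie algebra, and Jost~\cite{Jost} extended the construction from $\mathbb R^d$ to all manifolds.

These deformations control the ambiguity of quantization. Cui~\cite[Theorem~4.5]{Cui} showed that Poisson structures on $M$ are the pairing-preserving geometric deformations of the curved $L_\infty$ algebra of $T^\vee_M$, and that the associated field theories are the Poisson sigma models. Their perturbative expansion gives Kontsevich's star product~\cite{CF,K03}. This is one quantization formula among many. Up to homotopy, the formulas given by graphs form a torsor under the group $\mathrm{GRT}_1$~\cite{D11}, as do the Drinfeld associators. Whether the classical geometry determines the quantization thus comes down to whether $\gamma(\pi)$ is a coboundary. For the tetrahedron no primitive is given by graphs, yet no Poisson structure with a nonzero class has been found. The problem is posed in~\cite[Section~7]{Kis} and is listed as open in~\cite{JK}.

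In this paper we solve it for all smooth Poisson manifolds. We prove (see Theorem~\ref{main}) that $\gamma(\pi)=[\pi,X]$ for a smooth vector field $X$, whatever the manifold, the Poisson structure and the cocycle. The same holds when $\pi$ depends on a formal parameter. Consequently $\mathrm{GRT}_1$ fixes every gauge class of formal Poisson structures, and the correspondence with star products does not depend on the quantization formula (see Theorem~\ref{quant}).

Where $\pi$ has constant rank, $\gamma(\pi)$ vanishes in Darboux coordinates. All the difficulty lies at the singular set, which for a $C^\infty$ structure has no finite stratification and may carry flat functions. We therefore look at $\pi$ on a ball of infinitesimal radius $r$ and discard everything that is $O(r^\infty)$. What remains is an analytic Poisson structure over a non-Archimedean field. For it we construct a primitive that is canonical up to Hamiltonian vector fields (see Proposition~\ref{exist}). The central point is that this primitive depends continuously on the Poisson structure (see Proposition~\ref{cont}). Both facts come from one estimate, whose constant depends only on $\gamma$ and the dimension (see Proposition~\ref{bound}). Continuity yields approximate primitives on all small balls of $M$. They agree up to Hamiltonian fields and errors $O(r^\infty)$, and a telescoping sum turns them into an exact primitive.

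Several earlier results are relevant. The tetrahedral deformation was known to be trivial in dimension two~\cite{K97}, and for Nambu--Poisson structures in dimensions three and four~\cite{BK,JSK}. An older vanishing result of a similar kind, due to Duflo and reported in~\cite{K99}, is that the odd traces of the adjoint representation act trivially on the invariant polynomials of a Lie algebra. In contrast, wheel cocycles act on the sheaf cohomology of polyvector fields by contraction with the odd Atiyah--Chern classes, and this action can be nonzero~\cite{DRW}.

Our tools have the following origins. We use Fedosov's method~\cite{D05,Fed} in an arbitrary gauge and in families over simplices, as in~\cite[Appendix~A]{Cui}. The interpolation between gauges is in the spirit of~\cite{Yek}, and the Darboux coordinates come from Weinstein's splitting theorem~\cite{Wei}. The treatment of codimension two is guided by Poisson blow-ups and logarithmic models~\cite{LP,Pol}. The fields of asymptotic numbers are those of Robinson~\cite{LR}; see also~\cite{Col}.

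The paper has the following plan.

In Section~\ref{sec2}, we attach cochains to tuples of curved $L_\infty$ structures and state the main theorem. Section~\ref{sec3} proves it in five steps, and Section~\ref{sec4} applies it to quantization.

Appendix~\ref{appA} constructs the cochains, and Appendix~\ref{appB} constructs Darboux coordinates with bounds.

\section{Curved $L_\infty$ structures and graph cocycles}\label{sec2}

We need Fedosov's construction over rings other than $C^\infty(M)$, so we begin with an algebraic formulation. All rings are commutative and contain $\mathbb Q$.

\subsection{General framework}

A \emph{pair} $(R,T)$ is a Lie--Rinehart algebra $T$ over $R$ that has a \emph{frame}, by which we mean a basis $\partial_1,\dots,\partial_d$ of commuting elements. Equivalently, the dual basis $\omega^1,\dots,\omega^d$ is closed in $\Omega=(\wedge^\bullet T^\vee,\dd)$. A \emph{morphism} $(R,T)\to(R',T')$ is a ring homomorphism together with an identification $T'=R'\otimes_RT$ that respects anchors and brackets. A Poisson structure is an element $\pi\in\wedge^2T$ with $[\pi,\pi]=0$. We write $\widehat{\operatorname{Sym}}\,T^\vee=R[[Y^1,\dots,Y^d]]$ and $\delta=\omega^i\,\partial/\partial Y^i$.

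\begin{Definition}
A \emph{Fedosov differential}, or simply a \emph{differential}, is a square-zero derivation $D=-\delta+\nabla+a$ of $\Omega[[Y]]$. Here $\nabla$ is a connection on $T$, and $a$ is a one-form with values in vector fields in $Y$ of order at least two.
\end{Definition}

Up to the sign of $\delta$, these are the Chevalley--Eilenberg differentials of the curved $L_\infty$ algebra $\mathfrak h$ of~\cite{Cui}, in all gauges. A frame gives the \emph{flat} differential $D^\flat=\dd-\delta$. By Lemma~\ref{torsor}, every differential is $g^{-1}D^\flat g$ for a unique automorphism
\[
g\colon\ Y^i\mapsto Y^i+\sum_{|\alpha|\ge2}g^i_\alpha Y^\alpha .
\]
We call the $g^i_\alpha\in R$ its \emph{coefficients}. They can be prescribed arbitrarily. Let $\tau^\flat$ be the Taylor expansion of polyvectors, so that $\tau^\flat f=\sum\partial^\alpha f\,Y^\alpha/\alpha!$ and $\tau^\flat\partial_i=\partial/\partial Y^i$. Then $\tau_D=g^{-1}\tau^\flat$ is the $D$-horizontal lift, and it does not depend on the frame.

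\begin{Definition}
A differential $D$ is \emph{Darboux} for $\pi$ if $\tau_D\pi$ does not depend on $Y$.
\end{Definition}

Fix a \emph{graph cocycle} $\gamma$. This is a rational cocycle in the graph complex made of connected graphs with $n$ vertices and $2n-2$ edges, without loops, in which every vertex is at least trivalent. In particular $n\ge4$. Real cocycles are linear combinations of rational ones. The cocycle acts as an $n$-ary operation on polyvector fields: the arguments are placed at the vertices, and each edge lets a vector leg at one end differentiate the coefficients at the other end. We abbreviate $\gamma(\alpha,\dots,\alpha)$ to $\gamma(\alpha)$. The operation is $\mathrm{GL}_d$-equivariant and is a Chevalley--Eilenberg cocycle for the Schouten bracket~\cite{Jost,K97,Wil}. Hence, for a polyvector field $\alpha$ of total degree two with coefficients in a commutative dg algebra,
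\begin{equation}\label{mc}
\dd\alpha+\tfrac12[\alpha,\alpha]=0\quad\Longrightarrow\quad \dd\gamma(\alpha)+[\alpha,\gamma(\alpha)]=0 .
\end{equation}

\begin{Proposition}\label{cochains}
On a pair with a Poisson structure $\pi$, there are elements $c_p\in\wedge^{2-p}T$, for $p=0,1,2$, that depend on $p+1$ differentials and have the following properties.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] We have $[\pi,c_0(A)]=0$ and
\begin{gather}
c_0(B)-c_0(A)=[\pi,c_1(A,B)],\label{id0}\\
c_1(B,C)-c_1(A,C)+c_1(A,B)=[\pi,c_2(A,B,C)],\label{id1}\\
c_2(B,C,D)-c_2(A,C,D)+c_2(A,B,D)-c_2(A,B,C)=0.\label{id2}
\end{gather}
\item[$(2)$] The $c_p$ commute with morphisms of pairs. In a frame, their components are rational polynomials in finitely many derivatives of the components of $\pi$ and of the coefficients of the differentials. These polynomials depend only on $\gamma$ and $d$, and are homogeneous of degree $n-p$ in $\pi$.
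\item[$(3)$] If all its arguments are Darboux, then $c_p=0$.
\item[$(4)$] We have $c_0(D^\flat)=\gamma(\pi)$.
\item[$(5)$] If $\pi$ does not involve $\partial_1$ and all arguments satisfy $g(Y^1)=Y^1$, then $c_p$ does not involve~$\partial_1$. For the product of a differential on $M$ with the flat one on a line, $c_0$ is then obtained by treating the coordinate on the line as a scalar.
\end{enumerate}
\end{Proposition}

The proof is in Appendix~\ref{appA}.

\subsection{Darboux differentials and bounds}

Let $R$ be a domain with fraction field $F$. A differential over $F$ is \emph{regular} for $(R,T)$ if it comes from this pair. By Proposition~\ref{cochains}(2), if $\pi\in\wedge^2T$ and all arguments are regular, then $c_p\in\wedge^{2-p}T$. We will use this constantly.

All absolute values are non-Archimedean and trivial on $\mathbb Q$. Suppose $F$ has one. The norm $\|\cdot\|$ of a tensor is the largest absolute value of its components in the frame. For $\theta\ge1$, a differential is \emph{$\theta$-bounded} if $|g^i_\alpha|\le\theta^{|\alpha|-1}$ for all $i$ and $\alpha$. The automorphisms $g$ with this property form a group.

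If $|\partial_if|\le|f|$ for all $f$, the frame spans a pair over the valuation ring, and $\theta$-boundedness depends only on this pair. The $1$-bounded differentials are the regular ones for it, and we call them \emph{integral}. Under an arbitrary change of frame, the new coefficients of a differential are universal polynomials in the old ones and in derivatives of the transition matrix and of its inverse.

Let $2s$ be the rank of $\pi$ over $F$, and let $\Pf_I$ be the Pfaffian of $(\pi^{ij})_{i,j\in I}$. A \emph{pivot sequence} $\sigma$ is a chain $I_1\subset\dots\subset I_s$ with $|I_k|=2k$ and $\Pf_{I_k}\ne0$. It is \emph{dominant} for an absolute value if $|\Pf_I|\le|\Pf_{I_k}|$ whenever $|I|=2k$.

\begin{Lemma}\label{pivot}
Every absolute value on $F$ has a dominant pivot sequence. Each pivot sequence $\sigma$ determines a Darboux differential $P^\sigma$ over $F$ with the following properties.
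\begin{enumerate}\itemsep=0pt
\item[$(1)$] Its coefficients lie in $R[1/\Pf_{I_1}\cdots\Pf_{I_s}]$. If $\pi$ does not involve $\partial_1$, then $g(Y^1)=Y^1$.
\item[$(2)$] If $|\partial_if|\le\theta|f|$ for all $i$ and $f$, and $\sigma$ is dominant, then $P^\sigma$ is $\theta$-bounded.
\item[$(3)$] Let $t\in R$ satisfy $\dd t=\omega^1$ and $\pi(\dd t,-)\in tT$. If $1\notin I_s$ and the $\Pf_{I_k}$ are units, then $P^\sigma$ is regular both for $T$ and for the span of $t\partial_1,\partial_2,\dots,\partial_d$.
\end{enumerate}
\end{Lemma}

The proof is in Appendix~\ref{appB}.

Given normed rings $F_\nu$ and an ultrafilter on the indices, the \emph{ultralimit} $\lim F_\nu$ is the ring of bounded families modulo those that tend to zero. An ultralimit of valued fields is a valued field, which is complete or algebraically closed if the $F_\nu$ are. Frames with $|\partial_if|\le\theta|f|$, for a fixed $\theta$, pass to the ultralimit. So does a family of differentials in which each coefficient is bounded. The $c_p$ commute with these limits by Proposition~\ref{cochains}(2), and a limit of Darboux differentials is Darboux.

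Call $D$ \emph{$N$-Darboux} if the Taylor coefficients of $\tau_D\pi$ of orders $1,\dots,N$ have norm less than $1/N$.

\begin{Lemma}\label{uniform}
For every $\varepsilon>0$ there is $N(\varepsilon)$ with the following property. If $|\partial_if|\le|f|$ for all $f$ and $\|\pi\|\le e^2$, then $|c_2(A,B,C)|<\varepsilon$ for all $2$-bounded $N(\varepsilon)$-Darboux differentials $A$, $B$, $C$.
\end{Lemma}

\begin{proof}
An ultralimit of counterexamples with $N\to\infty$ would contradict Proposition~\ref{cochains}(3).
\end{proof}

We take $N(\varepsilon)$ to be nondecreasing as $\varepsilon\to0$.

\subsection{The graph deformation of a smooth Poisson manifold}

Every smooth manifold $M$ carries a Fedosov differential $D$ \cite{Cui,D05}. The elements $c_0(D)$ on coordinate charts glue to a bivector field on $M$. This is the globalization of $\gamma(\pi)$. By~\eqref{id0}, its Poisson cohomology class does not depend on $D$, and on an open subset of $\mathbb R^d$ it is the class of $\gamma(\pi)$.

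\begin{Theorem}\label{main}
Let $M$ be a smooth manifold with a Fedosov differential $D$, and let $\gamma$ be a graph cocycle. For every $C^\infty$ Poisson structure $\pi$ on $M$, there is a $C^\infty$ vector field $X$ on $M$ such that
\[
c_0(D)=[\pi,X].
\]
The same holds for every Poisson structure $\pi\in\Gamma(\wedge^2T_M)[[\hbar]]$, with $X\in\Gamma(T_M)[[\hbar]]$.
\end{Theorem}

\section{Construction of the primitive}\label{sec3}

The proof of Theorem~\ref{main} has five steps.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] Over a regular ring, a Darboux differential gives a primitive with poles. Along each divisor, a canonical Hamiltonian removes the pole (see Lemma~\ref{polar}).
\item[$(2)$] On a non-Archimedean disc, these Hamiltonians satisfy a universal bound (see Proposition~\ref{bound}).
\item[$(3)$] The bound implies that one Hamiltonian works for all divisors (see Proposition~\ref{exist}).
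\item[$(4)$] It also implies that this Hamiltonian depends continuously on $\pi$ (see Proposition~\ref{cont}).
\item[$(5)$] Continuity gives compatible approximate primitives on small balls (see Lemma~\ref{cocycle}), which we glue.
\end{enumerate}

\subsection{Step 1: Polar parts}

A pair $(R,T)$ is \emph{smooth} if $R$ is a regular Noetherian domain and $\dd\colon\p R_\p/\p^2R_\p\to T^\vee\otimes\kappa(\p)$ is injective for every prime $\p$. The Tate algebra $k\la x_1,\dots,x_d\ra$ over a complete valued field, with the frame $\partial/\partial x_i$, is smooth by the Jacobian criterion~\cite[Section~30]{Mat}. The completion of a smooth pair at a prime of height two is smooth. Indeed, if $(f)$ is a prime of height one in it, then some $\partial_if$ has smaller order than $f$ and is not divisible by $f$.

Let $\pi$ be a Poisson structure on a smooth pair, and let $\p$ be a prime of height one with uniformizer $t$. Replacing one of the $\omega^i$ by $\dd t$ gives a frame $e_1,\dots,e_d$ of $T_\p$ with $e_it=\delta_{i1}$. Call $\p$ \emph{Poisson} if $\pi(\dd t,-)\in tT_\p$. In that case let $L_\p\subset T_\p$ consist of the fields that preserve $\p R_\p$; it has the frame $te_1,e_2,\dots,e_d$. Otherwise let $L_\p=T_\p$. In both cases $\pi\in\wedge^2L_\p$.

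There is a differential $D_\p$ that is regular for both $L_\p$ and $T_\p$, for instance the flat differential of $e_1,\dots,e_d$. There is also a Darboux differential $P_\p$ that is regular for $L_\p$. If $\p$ is Poisson, this is Lemma~\ref{pivot}(2) for the $t$-adic absolute value. If not, consider the ideal $J_k\subset R_\p$ generated by the Pfaffians of size $2k\le2s$. The fields $\pi(\omega^i,-)$ preserve $\pi$, hence $J_k$, but they do not all preserve $\p R_\p$. So $J_k=R_\p$, and Lemma~\ref{pivot}(1) applies.

For a Darboux differential $Q$ over $F=\Frac R$ and a regular differential $D$, put
\[
\ell_\p(Q,D)=c_2(Q,P_\p,D_\p)+c_2(Q,D_\p,D)\ \in\ F/R_\p .
\]

\begin{Lemma}\label{polar}
The class $\ell_\p(Q,D)$ does not depend on $P_\p$ and $D_\p$. Moreover:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] $\ell_\p(Q,D')=\ell_\p(Q,D)+c_2(Q,D,D')$ and $\ell_\p(Q',D)=\ell_\p(Q,D)-c_2(Q,Q',D)$.
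\item[$(2)$] $c_1(Q,D)+[\pi,\ell_\p(Q,D)]\in T_\p$.
\item[$(3)$] If $Q$ is regular for $T_\p$, then $\ell_\p(Q,D)=0$. For any $Q$, only finitely many $\ell_\p(Q,D)$ are nonzero.
\item[$(4)$] Let $R\to R'$ be an injective morphism of smooth pairs, and let $\p'\subset R'$ have height one. Either $\p=\p'\cap R$ is zero and $\ell_{\p'}=0$, or $\p$ has height one and $\ell_{\p'}$ is the image of $\ell_\p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $b(A,B)=c_2(Q,A,B)$. It vanishes when $A$ and $B$ are Darboux, and~\eqref{id2} gives
\begin{equation}\label{b}
c_2(A,B,C)=b(A,B)+b(B,C)-b(A,C).
\end{equation}
So $b(A,B)+b(B,C)\equiv b(A,C)$ modulo $R_\p$ whenever the three differentials are all regular for $L_\p$, or all regular for $T_\p$. The triples $(P_\p',P_\p,D_\p)$, $(P_\p,D_\p,D'_\p)$ and $(D_\p,D_\p',D)$ give the independence, and $(D_\p,D,D')$ gives the first formula in (1). The second follows by applying~\eqref{b} to both terms of $\ell_\p(Q',D)$.

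By~\eqref{id1}, the expression in (2) equals $c_1(P_\p,D_\p)+c_1(D_\p,D)$, which lies in $T_\p$.

If $Q$ is regular for $T_\p$, then $\pi$ is parallel for its connection. The ideals $J_k$ are then stable under $T_\p$, so they equal $R_\p$. A dominant pivot sequence for the frame $e_i$ therefore has unit Pfaffians, and it avoids the index $1$ if $\p$ is Poisson. By Lemma~\ref{pivot}(1) and (3), we may take $P_\p=D_\p=P^\sigma$. All arguments in the definition of $\ell_\p$ are now regular, so $\ell_\p=0$. The finiteness follows for $Q=P^\sigma$ from Lemma~\ref{pivot}(1), and for any $Q$ from (1).

In (4), the differentials of the elements of $\p$ are proportional modulo $\p'$, so $\p$ has height at most one. If $\p=0$, then $Q$ is regular at $\p'$. Otherwise $\dd t$ is nonzero modulo $\p'$, so $t$ is a uniformizer of $\p'$, and the same $P_\p$ and $D_\p$ can be used there.
\end{proof}

\begin{Definition}
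A \emph{solution} for $(Q,D)$ is an element $h\in F$ with $h\equiv\ell_\p(Q,D)$ modulo $R_\p$ for every prime $\p$ of height one. Its \emph{primitive} is $X(h)=c_1(Q,D)+[\pi,h]$.
\end{Definition}

Since $R$ is normal, a solution is unique up to $R$, and Lemma~\ref{polar}(2) and~\eqref{id0} give
\begin{equation}\label{prim}
X(h)\in T,\qquad [\pi,X(h)]=c_0(D).
\end{equation}
Solutions remain solutions under injective morphisms of smooth pairs. They are carried to solutions for $(Q,D')$ and $(Q',D)$ by
\begin{equation}\label{transport}
h\mapsto h+c_2(Q,D,D'),\qquad h\mapsto h-c_2(Q,Q',D).
\end{equation}
By~\eqref{id1}, the second map does not change $X(h)$.

\subsection{Step 2: The estimate on a disc}

Let $K$ be a complete, algebraically closed, nontrivially valued field with commuting derivations $\partial_2,\dots,\partial_d$ such that $|\partial_ia|\le|a|$. We call $R=K\la y\ra$ a \emph{disc over $K$}. Its frame consists of $\partial_1=\partial/\partial y$ and the $\partial_i$ acting on coefficients. This pair is smooth, and its nonzero primes are the $(y-a)$ with $|a|\le1$. Solutions exist, because we can add up principal parts.

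Such fields $K$ will arise as completed algebraic closures. The bound $|\partial a|\le|a|$ passes from a complete field to its finite extensions, since in residue characteristic zero these are tame. The ring of integers of the unramified part is \'etale, and the rest has an orthogonal basis of radicals.

A closed disc $v=\{|y-a|\le\rho\}$ with $|a|\le1$ and $0<\rho\le1$ defines the absolute value $|\sum c_j(y-a)^j|_v=\max|c_j|\rho^j$ on $F$. It satisfies $|\partial_if|_v\le\rho^{-1}|f|_v$ for all $i$. For a closed or open disc $B$, let $\pp_Bf$ be the sum of the principal parts of $f$ at its poles in $B$. We omit the subscripts for the unit disc. The Mittag-Leffler decomposition~\cite[Section~2.2]{FvP} gives
\begin{equation}\label{ml}
|\pp_vf|_v=\max_B|\pp_Bf|_v\le|f|_v,
\end{equation}
where $B$ runs over the open discs of radius $\rho$ in $v$. If $f=\pp_vf$, and $v'\supset v$ has radius $\rho'$, then the expansion of $f$ at infinity shows that
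\begin{equation}\label{decay}
|\partial_1f|_v=\rho^{-1}|f|_v,\qquad \rho\,|f|_v\ge\rho'|f|_{v'} .
\end{equation}

The next lemma traces a large principal part back to a small disc.

\begin{Lemma}\label{descent}
Let $0<\rho<1$ and $\eta>0$, and let $f_\sigma\in F$ be given for every pivot sequence $\sigma$. Assume that, whenever $\sigma$ and $\sigma'$ are both dominant at a disc $v$ of radius at least $\rho$, the difference $f_\sigma-f_{\sigma'}$ is congruent modulo $R$ to an element $f$ with $|f|_v\le\eta$. Suppose that $N=|\pp f_\sigma|>\eta$ for some $\sigma$ dominant at the unit disc. Then there are a disc $v$ of radius $\rho$ and a sequence $\sigma'$ dominant at $v$ such that $|\pp_vf_{\sigma'}|_v\ge N/\rho$.
\end{Lemma}

\begin{proof}
Consider the discs $v$ of radius $s\ge\rho$ for which $s|\pp_vf_\sigma|_v\ge N$ with some $\sigma$ dominant at~$v$. Each can be centred at one of the finitely many poles of the $f_\sigma$. For a fixed centre, dominance is a closed condition on $s$, and $\pp_vf_\sigma$ is eventually equal to its limiting value when $s$ decreases to a limit. So there is such a disc $v$ of minimal radius $s$.

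Suppose $s>\rho$. By~\eqref{ml}, some open disc $B\subset v$ of radius $s$ has $|\pp_Bf_\sigma|_v\ge N/s>\eta$. Some $\sigma'$ is dominant along a sequence of concentric closed discs that exhausts $B$. It is then dominant at $v$, so $|\pp_Bf_{\sigma'}|_v\ge N/s$ by the assumption and~\eqref{ml}. A late disc of the sequence contains all the poles of $f_{\sigma'}$ in $B$. By~\eqref{decay}, it contradicts the minimality of $s$.
\end{proof}

If $v$ has centre $a$ and radius $|\varpi|$, with $\varpi\in K$, put $y'=(y-a)/\varpi$. Then $K\la y'\ra$ is again a disc over $K$, whose frame is dual to $\dd y',\omega^2,\dots,\omega^d$. The inclusion $R\subset K\la y'\ra$ is a morphism of pairs. The transition matrix between the two frames and its inverse are bounded at $v$ by $|\varpi|^{-1}$. Call $v$ \emph{admissible} if $\|\pi\|\le1$ on $K\la y'\ra$ in the new frame.

\begin{Lemma}\label{dich}
Suppose that $\|\pi\|\le1$ and that $v$ is not admissible. Then, for some $i\ge2$, the field $\xi=\pi(\omega^i,-)$ satisfies $|\pp_v(\xi f)|_v\ge|\pp_vf|_v$ for all $f$.
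\end{Lemma}

\begin{proof}
The form $\varpi\,\dd y'=\dd y-\dd a-(y-a)\,\dd\varpi/\varpi$ has norm at most one on the unit disc. Hence $\pi(\omega^i,\dd y')$ is a constant $u_i\in K$ plus an element of $K\la y'\ra$ of norm at most one. Since $v$ is not admissible, some $|u_i|>1$. Thus $\xi$ is $u_i\,\partial/\partial y'$ plus an operator of norm at most one, and $\xi$ preserves $K\la y'\ra$. Now \eqref{ml} and~\eqref{decay} give $|\pp_v(\xi f)|_v=|u_i|\,|\pp_vf|_v$.
\end{proof}

\begin{Proposition}\label{bound}
There is a constant $C\ge1$, depending only on $\gamma$ and $d$, with the following property. Let $\pi$ be a Poisson structure on a disc with $\|\pi\|\le1$. Let $Q$ be Darboux and $D$ regular, and let both be integral. Then every solution $h$ for $(Q,D)$ satisfies $|\pp h|\le C$.
\end{Proposition}

\begin{proof}
By~\eqref{transport} and~\eqref{ml}, the number $E=\max(1,|\pp h|)$ does not depend on $Q$, $D$ or $h$. Every admissible disc has such an invariant. Fix $\varpi\in K$ with $\frac14\le|\varpi|\le\frac12$. At a disc $v$ of radius at least $\frac14$, consider the differential $D^\flat$ and the $P^\sigma$ with $\sigma$ dominant at $v$. If the radius is $|\varpi|$, include also the differentials that are integral for the frame of $v$. By Lemma~\ref{pivot}(2) and Proposition~\ref{cochains}(2), the values of $c_1$ and $c_2$ on these differentials are bounded at $v$ by a constant $C\ge1$ that depends only on $\gamma$ and $d$.

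Suppose $E>C$. Apply Lemma~\ref{descent}, with $\eta=C$, to solutions $h_\sigma$ for $(P^\sigma,D^\flat)$. We obtain a disc $v$ of radius $|\varpi|$ and a sequence $\sigma$ dominant at $v$ with $|\pp_vh_\sigma|_v\ge2E$. The field $c_1(P^\sigma,D^\flat)+[\pi,h_\sigma]$ has no poles. If $v$ were not admissible, Lemma~\ref{dich} would therefore give $|\pp_vh_\sigma|_v\le C$. So $v$ is admissible, and by~\eqref{transport} its invariant is at least $2E$.

Repeating the argument, we find nested admissible discs $v_j$ of radii $|\varpi|^j$ whose invariants $E_j$ tend to infinity. They shrink to a point $a\in K$. Put $t=y-a$ and $\p=(t)$. In the coordinate $y_j$ of $v_j$ we have $t=\varpi^j(y_j-a_j)$ with $|a_j|\le1$, so
\[
\frac{\dd t}t=j\,\frac{\dd\varpi}\varpi+\frac{\dd y_j-\dd a_j}{y_j-a_j}.
\]
Thus the frame dual to $\dd t/t,\omega^2,\dots,\omega^d$ spans the same pair over the valuation ring of $v_j$ as the frame of $v_j$. In particular $|\pi(\dd t/t,\omega^i)|_{v_j}\le1$ for all $j$, so $\p$ is Poisson.

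Let $D_\p$ be the flat differential of the coframe $\dd t,\omega^2,\dots,\omega^d$, which is regular on $R$. In the logarithmic frame, each coefficient of $P_\p$ and of $D_\p$ lies in $R_\p$, so it stays bounded along the $v_j$. A solution for $(P_\p,D_\p)$ has no pole at $a$, by the definition of $\ell_\p$, and hence no pole in $v_j$ for large $j$. By~\eqref{transport} and Proposition~\ref{cochains}(2), the $E_j$ are bounded. This is a contradiction.
\end{proof}

\subsection{Step 3: Existence of solutions}

\begin{Proposition}\label{exist}
On every smooth pair, solutions exist.
\end{Proposition}

\begin{proof}
The Cousin complex of a regular ring is exact~\cite{Sharp}:
\[
0\to R\to F\to\bigoplus_{\operatorname{ht}\p=1}F/R_\p\to\bigoplus_{\operatorname{ht}\m=2}H^2_\m(R_\m).
\]
We must show that the image $\varrho$ of $(\ell_\p)$ in each $H=H^2_\m(R_\m)$ vanishes. By Lemma~\ref{polar}(1), $\varrho$ does not depend on $Q$ and $D$. Completion does not change $H$, so by Lemma~\ref{polar}(4) we may assume that $R$ is complete and local of dimension two. Choose parameters $y_1$, $y_2$ and a frame with $e_iy_j=\delta_{ij}$. Then $R=\kappa[[y_1,y_2]]$, where $\kappa$ is the common kernel of $e_1$ and $e_2$. The module $H=R_{y_1y_2}/(R_{y_1}+R_{y_2})$ has the $\kappa$-basis $y_1^{-a}y_2^{-b}$ with $a,b\ge1$, and we filter it by $a+b$.

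Derivations act on the Cousin complex, and Lemma~\ref{polar}(2) shows that every field $\pi(\omega,-)$ with $\omega\in T^\vee$ annihilates $\varrho$. Suppose $\varrho\ne0$. A field that does not preserve $\m$ acts on leading terms by a nonzero $\kappa$-linear combination of $e_1$ and $e_2$. This action is injective, since $H$ is free of rank one over $\kappa[e_1,e_2]$. So all the fields $\pi(\omega,-)$ preserve $\m$. If $\{y_1,y_2\}\notin\m^2$, we can choose the parameters so that $\{y_2,y_1\}\equiv y_1$ modulo $\m^2$. Then $\{y_2,-\}$ multiplies the leading term $y_1^{-a}y_2^{-b}$ by $-a$, and is again injective. Hence $\{y_1,y_2\}\in\m^2$.

Let $K$ be the completed algebraic closure of $\kappa((y_2))$, with the $y_2$-adic absolute value normalized so that $|y_2|<1/C$. The substitution $y_1=yy_2$ embeds $R$ in the disc $K\la y\ra$, whose frame is
\[
y_2e_1,\quad y_1e_1+y_2e_2,\quad e_3,\ \dots,\ e_d .
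\]
The previous paragraph shows that $\|\pi\|\le1$. The induced absolute value on $F$ is the $\m$-adic one. Let $Q$ be an integral Darboux differential over $F$, and let $D$ be the flat differential of $e_1,\dots,e_d$, which is also integral.

Choose $f\in R$, of order $m$, with $f\ell_\p(Q,D)=0$ for all $\p$. A linear change of $y_1$, $y_2$ over $\mathbb Q$ affects neither $D$ nor the notion of integrality. After such a change we may assume that $f$ is a Weierstrass polynomial of degree $m$ in $y_1$. Since $R[1/y_2]/(f)=\kappa((y_2))[y_1]/(f)$, there is $g\in\kappa((y_2))[y_1]$, of degree less than $m$, such that $g/f\equiv\ell_\p$ for all $\p\ne(y_2)$.

On $K\la y\ra$, the function $g/f$ is a solution. It equals its principal part, because the roots of $f$ satisfy $|y|\le1$. Proposition~\ref{bound} gives $|g/f|<|y_2|^{-1}$, so $g$ has order at least $m$. As its degree in $y_1$ is less than $m$, it lies in $R$. Thus $g/f$ has no pole along $(y_2)$, where $\ell_\p=0$. It is a solution over $R$, and $\varrho=0$.
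\end{proof}

\subsection{Step 4: Continuity}

Let $k$ be a complete nontrivially valued field. We give $\Frac k\la x\ra$ the Gauss norm. Single out one coordinate $y=x_i$, and let $K$ be the completed algebraic closure of the fraction field of the Tate algebra in the other coordinates. Then $k\la x\ra\to K\la y\ra$ is an isometric morphism of smooth pairs. Let $\pp^i$ denote the principal part on this disc.

\begin{Lemma}\label{hartogs}
The distance from $f\in\Frac k\la x\ra$ to $k\la x\ra$ is at most $\max_i|\pp^if|$.
\end{Lemma}

\begin{proof}
The distance is attained, because ideals of $k\la x\ra$ are strictly closed~\cite[Section~5.2.7]{BGR}. If it is not zero, we may assume that it equals $|f|=1$. Suppose $|\pp^if|<1$ for every $i$. Then the reduction of $f$ is a rational function that is polynomial in each variable, so it is a polynomial. Subtracting a lift lowers $|f|$, which is a contradiction.
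\end{proof}

Now let $k_\nu$ be complete nontrivially valued fields, and let $k$ be a subfield of $\lim k_\nu$. Then $k\la x\ra$ embeds isometrically in $\lim k_\nu\la x\ra$, and we write $f_\nu\to f$ when the family $f_\nu$ represents $f\in k\la x\ra$. For fractions, this notation means that the numerators and denominators converge, the latter to a nonzero limit. For tensors and differentials it applies to each component or coefficient. Every object over $k$ is a limit in this sense.

In the following statement the ranks of $\pi_\nu$ and $\pi$ may differ, and nothing is assumed about the singularities of $\pi_\nu$.

\begin{Proposition}\label{cont}
Let $\pi_\nu\to\pi$ be Poisson structures and let $D_\nu\to D$ be regular differentials. Let $P$ be Darboux for $\pi$, let $h$ be a solution for $(P,D)$, and choose any $P_\nu\to P$ and $h_\nu\to h$. Let $Q_\nu$ be the Darboux differential of a pivot sequence of $\pi_\nu$ that is dominant for the Gauss norm. Then there are solutions $\hat h_\nu$ for $(Q_\nu,D_\nu)$ such that
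\[
\bigl|\hat h_\nu-c_2(Q_\nu,P_\nu,D_\nu)-h_\nu\bigr|\to0 .
\]
\end{Proposition}

\begin{proof}
By homogeneity we may assume $\|\pi_\nu\|\le1$. Statements about $\nu$ are meant to hold on a set of the ultrafilter. For each pivot sequence $\sigma$ of $\pi_\nu$, let $Q^\sigma_\nu$ be its Darboux differential, choose a solution $\hat h_\nu^\sigma$ for $(Q_\nu^\sigma,D_\nu)$, and put
\[
\Delta^\sigma_\nu=\hat h_\nu^\sigma-c_2(Q_\nu^\sigma,P_\nu,D_\nu)-h_\nu .
\]
Suppose the claim fails. By Lemma~\ref{hartogs}, there are $\varepsilon>0$ and a coordinate $y$ such that $|\pp\Delta_\nu^\sigma|\ge\varepsilon$ on the corresponding disc $K_\nu\la y\ra$, for the sequence $\sigma$ that defines $Q_\nu$. Fix $0<\rho<\frac12\min(1,\varepsilon/C)$, and choose $\varpi_\nu\in K_\nu$ with $\rho\le|\varpi_\nu|\le2\rho$.

Let $v_\nu$ be any discs of radius at least $\rho$. Let $\mathbb F$ be the ultralimit of the fields of meromorphic functions on them, with the absolute values $|\cdot|_{v_\nu}$. The $v_\nu$ converge to a disc of positive radius over $K=\lim K_\nu$, on which no nonzero element of $k\la x\ra$ has norm zero. Hence $\Frac k\la x\ra$ embeds in $\mathbb F$, and $P_\nu$, $h_\nu$ have the limits $P$, $h$ there. If $\sigma$ is dominant at $v_\nu$, then $Q^\sigma_\nu$ is $\rho^{-1}$-bounded, and its limit in $\mathbb F$ is Darboux for $\pi$. By Proposition~\ref{cochains}(3),
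\begin{equation}\label{small}
\|c_1(Q^\sigma_\nu,P_\nu)\|_{v_\nu}\to0,\qquad |c_2(Q^\sigma_\nu,Q_\nu^{\sigma'},P_\nu)|_{v_\nu}\to0
\end{equation}
for dominant $\sigma$ and $\sigma'$. Since the $v_\nu$ were arbitrary, the convergence is uniform in the disc.

By \eqref{transport} and~\eqref{id2}, we have $\Delta^\sigma_\nu-\Delta_\nu^{\sigma'}\equiv c_2(Q^\sigma_\nu,Q_\nu^{\sigma'},P_\nu)$ modulo $k_\nu\la x\ra$. So Lemma~\ref{descent} applies with $\eta=\varepsilon/2$. It gives discs $v_\nu$ of radius $|\varpi_\nu|$, and a sequence $\sigma$ dominant at $v_\nu$, with
\begin{equation}\label{large}
|\pp_{v_\nu}\Delta^\sigma_\nu|_{v_\nu}\ge\varepsilon/2\rho>C .
\end{equation}

Suppose first that the $v_\nu$ are not admissible. By~\eqref{id1},
\[
[\pi_\nu,\Delta^\sigma_\nu]=X(\hat h^\sigma_\nu)-\bigl(c_1(P_\nu,D_\nu)+[\pi_\nu,h_\nu]\bigr)-c_1(Q_\nu^\sigma,P_\nu).
\]
The first term has no poles. The second converges to $X(h)$, which has no poles, and the third tends to zero by~\eqref{small}. So the principal part of the left side on $v_\nu$ tends to zero. By Lemma~\ref{dich}, this contradicts~\eqref{large}.

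Suppose now that the $v_\nu$ are admissible, with coordinate $y'$. Then $\|\pi\|\le1$ on the disc $K\la y'\ra\subset\mathbb F$. Let $D'_\nu$ and $D'$ be the flat differentials of the new frames. Let $Q_\nu'$ and $P'$ be Darboux differentials for $\pi_\nu$ and $\pi$ that are integral in these frames. By Proposition~\ref{bound}, there are solutions $\hat h'_\nu$ for $(Q'_\nu,D'_\nu)$ and $h'$ for $(P',D')$ of norm at most $C$. By~\eqref{transport},
\begin{align*}
\hat h^\sigma_\nu&\equiv\hat h'_\nu+c_2(Q'_\nu,D'_\nu,D_\nu)-c_2(Q'_\nu,Q^\sigma_\nu,D_\nu)&&\text{modulo }K_\nu\la y'\ra,\\
h&\equiv h'+c_2(P',D',D)-c_2(P',P,D)&&\text{modulo }K\la y'\ra .
\end{align*}
Substitute this in $\Delta_\nu^\sigma$ and pass to $\mathbb F$, dropping the index $\nu$. There the four differentials $Q^\sigma$, $Q'$, $P$, $P'$ are Darboux. Expanding each $c_2$ by~\eqref{b}, with $b=c_2(P',-,-)$, leaves
\[
\hat h'-h'+c_2(P',Q',D').
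\]
This has norm at most $C$. So $\Delta_\nu^\sigma$ is within $C+o(1)$ of $K_\nu\la y'\ra$, which again contradicts~\eqref{large}.
\end{proof}

\subsection{Step 5: Gluing over all scales}

We return to $M$. It suffices to treat $\pi\in\Gamma(\wedge^2T_M)[[\hbar]]$, since we can set $\hbar=0$ afterwards. By Borel's lemma, $\pi$ and $c_0(D)$ are the Taylor series at $\hbar=0$ of smooth bivector fields on $M\times\mathbb R$ tangent to $M$. We denote these by the same symbols. The Jacobi identity holds to infinite order at $\hbar=0$. We extend $D$ by the flat differential on $\mathbb R$, as in Proposition~\ref{cochains}(5), and put $d=\dim M+1$.

Fix a complete Riemannian metric. For $j\ge1$ put $r=2^{-j}$ and choose a maximal $r$-separated subset of $M$. The open balls $b$ of radius $2r$ around its points are the \emph{balls of scale $j$}. They carry a partition of unity $\varphi_b$. On each compact set the multiplicity of these covers is bounded, and the derivatives of $\varphi_b$ of order $l$ are $O(r^{-l})$. Let $x_b$ consist of normal coordinates at the centre of $b$ and of $\hbar$, all divided by $r$.

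A \emph{cluster} is a tuple of at most three balls that have a common point and whose scales differ by at most one. Let $I$ be the set of clusters of a given length whose centres lie in a given compact set. For $i\in I$, let $r_i$ and $x$ be the parameter $r$ and the coordinates of the first ball $b$. In these coordinates $\bar b\times[-r,r]$ is a fixed compact set $U\subset\mathbb R^d$. There are finitely many clusters at each scale, and we freely discard finitely many elements of $I$.

Let $\mathcal A$ be the ring of real families $(a_i)_{i\in I}$ that are $O(r_i^{-N})$ for some $N$. Let $Z$ be the compact space of nonprincipal ultrafilters on $I$. For $\zeta\in Z$,
\[
|a|_\zeta=\lim\nolimits_\zeta|a_i|^{1/|\log r_i|}
\]
is a multiplicative non-Archimedean seminorm. It is continuous in $\zeta$ and trivial on $\mathbb R$, and $|r|_\zeta=1/e$. The quotient of $\mathcal A$ by its kernel is a field, whose completion we call $k_\zeta$.

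Let $\mathcal E$ be the ring of families $u_i\in C^\infty(U)$ such that, for every $N$, there is $q\in\mathcal A[x]$ with $\|u_i-q_i\|_{C^N}=O(r_i^N)$. As $N$ grows, these polynomials converge to an element $u_\zeta\in k_\zeta\la x\ra$, uniformly in $\zeta$. The map $u\mapsto u_\zeta$ respects products and derivatives, and $|u_\zeta|$ is continuous in $\zeta$. Moreover,
\begin{equation}\label{transfer}
|u_\zeta|<e^{-m}\ \text{ for all }\zeta\quad\Longrightarrow\quad\|u_i\|_{C^m}\le r_i^m\ \text{ for all but finitely many }i .
\end{equation}
To see this, take $q$ for $N=m+1$ and apply the hypothesis at an ultrafilter containing the exceptional set.

By Taylor's formula, the components of $\pi$ and $c_0(D)$ and the coefficients of $D$ belong to~$\mathcal E$. Functions that are flat along $\hbar=0$ map to zero. So each $k_\zeta\la x\ra$ carries a Poisson structure $\pi$ with $\|\pi\|\le e^2$, and a regular differential $D$.

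The coordinates of the other balls of a cluster also belong to $\mathcal E$. They differ by $O(r)$ from an affine map that is bounded and has a bounded inverse. Hence, if $\zeta'$ is the image of $\zeta$ under the projection to one of the balls, we get an isometric morphism $k_{\zeta'}\la x\ra\to k_\zeta\la x\ra$. It preserves $\pi$, $D$, solutions, the norms of tensors, and $2$-boundedness.

\begin{Definition}
A \emph{datum} is a triple $(A,f,X)$. Here $A$ is a differential with finitely many nonzero coefficients, these coefficients and $f$ are quotients of elements of $\mathcal A[x]$, and $X$ is a vector field tangent to $M$ with components in $\mathcal A[x]$. The datum is \emph{$\varepsilon$-canonical} at $\zeta$ if its denominators are nonzero at $\zeta$, if $A$ is $2$-bounded and $N(\varepsilon)$-Darboux there, and if
\begin{equation}\label{canon}
|h-c_2(Q,A,D)-f|<\varepsilon,\qquad\|X(h)-X\|<\varepsilon
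\end{equation}
for some $2$-bounded Darboux differential $Q$ and some solution $h$ for $(Q,D)$ over $k_\zeta\la x\ra$.
\end{Definition}

If~\eqref{canon} holds for one such $Q$, it holds for every other one, $Q'$. Indeed, transporting $h$ by~\eqref{transport} changes the first expression by $-c_2(Q,Q',A)$, to which Lemma~\ref{uniform} applies.

\begin{Lemma}\label{select}
For every $\varepsilon>0$ there is a datum that is $\varepsilon$-canonical at all $\zeta\in Z$.
\end{Lemma}

\begin{proof}
Fix $\zeta$. Let $P=P^\sigma$ with $\sigma$ dominant for the Gauss norm, and let $h$ be a solution for $(P,D)$, which exists by Proposition~\ref{exist}. The field $X(h)$ is tangent to $M$, by Proposition~\ref{cochains}(5) and Lemma~\ref{pivot}(1). Truncate $P$ at a high order and approximate its coefficients to obtain an integral $N(\varepsilon)$-Darboux differential $A$. Then choose $f$ and $X$ so that~\eqref{canon} holds with $Q=P$.

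We claim that this datum is $\varepsilon$-canonical on a neighbourhood of $\zeta$. The conditions on $A$ and on the denominators are open. If the claim fails, there is therefore a family $\zeta_\nu$, converging to $\zeta$ along an ultrafilter, at which~\eqref{canon} cannot be satisfied. By continuity of the seminorms, $k_\zeta$ embeds in $\lim k_{\zeta_\nu}$, and $u_{\zeta_\nu}\to u_\zeta$ for all $u\in\mathcal E$. Take $Q_\nu$ and $\hat h_\nu$ from Proposition~\ref{cont}. In the ultralimit for the Gauss norms, $Q$ is Darboux and $\hat h=h+c_2(Q,P,D)$. By \eqref{id1} and~\eqref{id2},
\begin{gather*}
c_1(Q,D)+[\pi,\hat h]=X(h),\\
\hat h-c_2(Q,A,D)-f=\bigl(h-c_2(P,A,D)-f\bigr)+c_2(Q,P,A).
\end{gather*}
By Lemma~\ref{uniform}, the inequalities~\eqref{canon} hold in the limit. They then hold for some $\nu$, which is a contradiction.

The sets $\{\zeta\mid S\in\zeta\}$, for $S\subset I$, form a basis of the topology of $Z$. By compactness, $I$ is a finite disjoint union of sets $S$, each with a datum that is $\varepsilon$-canonical at all $\zeta\ni S$. We define the coefficients of the required datum separately on each $S$.
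\end{proof}

\begin{Lemma}\label{cocycle}
There are smooth vector fields $X_b$ on $b\times[-r,r]$, tangent to $M$, for all balls $b$, and smooth functions $g_{bb'}$ on $b\times[-r,r]$, for all clusters $(b,b')$, such that
\begin{equation}\label{errors}
[\pi,X_b]-c_0(D),\qquad X_b-X_{b'}-[\pi,g_{bb'}],\qquad g_{bb'}+g_{b'b''}-g_{bb''}
\end{equation}
are $O(r^N)$ in the $C^N$ norm for every $N$, uniformly over compact subsets of $M$.
\end{Lemma}

\begin{proof}
Exhaust $M$ by compact sets $M_m$, each in the interior of the next. For the balls centred in $M_m$, Lemma~\ref{select} gives a datum with $\varepsilon=e^{-m-2}$. We say that it has \emph{level} $m$.

Consider the clusters $(b,b')$ centred in $M_m$, and give $b$ and $b'$ data $(A,f,X)$ and $(A',f',X')$ of fixed levels in $\{m,m+1\}$. At any $\zeta$, choose solutions $h$ and $h'$ as in~\eqref{canon}, for a common $Q$. Then $h-h'\in k_\zeta\la x\ra$. By~\eqref{id2} and Lemma~\ref{uniform}, it is within $\varepsilon$ of
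\[
w=f-f'-c_2(A,A',D).
\]
The function $w$ does not involve $Q$. It is a quotient of elements of $\mathcal E$ whose denominator is nonzero at every $\zeta$. So $|w-g|$ is continuous in $\zeta$ for each $g\in\mathcal A[x]$. The compactness argument of Lemma~\ref{select} gives one $g\in\mathcal A[x]$ with $|w-g|<\varepsilon$ at every $\zeta$. This defines $g_{bb'}$.

At any ultrafilter on the clusters of length three, we can choose $h$, $h'$, $h''$ for a common $Q$. The three functions $g$ are then within $\varepsilon$ of $h-h'$, $h'-h''$ and $h-h''$. Together with~\eqref{prim} and $X(h)-X(h')=[\pi,h-h']$, this shows that the expressions~\eqref{errors} have norm less than $e^2\varepsilon=e^{-m}$ at every ultrafilter. By~\eqref{transfer}, their $C^m$ norms in the rescaled coordinates are at most $r^m$ at all scales $j\ge j_m$, for all choices of levels in $\{m,m+1\}$.

Take the $j_m$ strictly increasing and use level $m$ at the scales $j_m\le j<j_{m+1}$. Set $X_b$ and $g_{bb'}$ equal to zero where they are not yet defined. Passing to fixed coordinates costs a fixed power of $r$ in each $C^N$ norm, while $m$ tends to infinity with $j$.
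\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take Taylor series at $\hbar=0$ in Lemma~\ref{cocycle}. Write $\approx$ for equality up to an error each of whose $\hbar$-coefficients is $O(2^{-jN})$ in $C^N$, for all $N$, on compact sets. This relation is preserved by $[\pi,-]$ and by multiplication by the $\varphi_b$. With $b$ and $b'$ of scale $j$, put
\[
u_b=\sum_{b'}\varphi_{b'}g_{bb'},\qquad X_j=\sum_b\varphi_b\bigl(X_b-[\pi,u_b]\bigr).
\]
On overlaps we have $u_b-u_{b'}\approx g_{bb'}$. Hence $X_j\approx X_b-[\pi,u_b]$ on each $b$, and $[\pi,X_j]\approx c_0(D)$.

Now let $b$ have scale $j$ and let $b'$ have scale $j+1$. Up to $\approx$, the function $g_{bb'}-u_b+u_{b'}$ does not depend on $b$ and $b'$. Therefore
\[
w_j=\sum_{b,b'}\varphi_b\varphi_{b'}\,(g_{bb'}-u_b+u_{b'})
\]
satisfies $X_j-X_{j+1}\approx[\pi,w_j]$. The series
\[
X=X_1+\sum_{j\ge1}\bigl(X_{j+1}-X_j+[\pi,w_j]\bigr)
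\]
converges in the $C^\infty$ topology, in each order of $\hbar$. Its partial sums differ from the $X_j$ by Hamiltonian vector fields. So $[\pi,X]=\lim_j[\pi,X_j]=c_0(D)$.
\end{proof}

\begin{Remark}
The construction is not effective, and we do not claim that $X$ can be chosen to be a differential polynomial in $\pi$.
\end{Remark}

\section{Graph cocycles in deformation quantization}\label{sec4}

A \emph{formal Poisson structure} is an element $\Pi\in\hbar\,\Gamma(\wedge^2T_M)[[\hbar]]$ with $[\Pi,\Pi]=0$. Gauge equivalences are the exponentials of elements of $\hbar\,\Gamma(T_M)[[\hbar]]$.

We recall how $\mathrm{GRT}_1$ acts on gauge classes~\cite{Jost,Wil}. An element of the group is represented by $\exp\gamma$, where $\gamma=\sum_{n\ge4}\gamma_n$ and $\gamma_n$ is a graph cocycle with $n$ vertices. Let $(\mathfrak g,D)$ be the dg Lie algebra of forms on $M$ with values in polyvector fields in $Y$. The fibrewise $L_\infty$ automorphisms $\exp t\gamma$, twisted by $D$, form a one-parameter group $\Phi_t$ of $L_\infty$ automorphisms of $(\mathfrak g,D)$. The quasi-isomorphism $\tau_D$ identifies gauge classes of formal Poisson structures with gauge classes of Maurer--Cartan elements in $\hbar\mathfrak g[[\hbar]]$, and the group element acts by $\Phi_1$.

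A \emph{stable formality morphism} is a formality morphism for Hochschild cochains that is given by graphs, in the sense of~\cite{D11}.

\begin{Theorem}\label{quant}
On every smooth manifold, $\mathrm{GRT}_1$ acts trivially on the gauge classes of formal Poisson structures. On an open subset of $\mathbb R^d$, any two stable formality morphisms send each formal Poisson structure to gauge equivalent star products.
\end{Theorem}

\begin{proof}
Write $\Pi=\hbar\pi$ and $\alpha_t=\Phi_t(\tau_D\Pi)$. Modulo any power of $\hbar$, the path $\alpha_t$ is polynomial in $t$. After absorbing constants in the $\gamma_n$, its initial velocity is $\dot\alpha_0=\sum_n\gamma_n(a+\alpha_0)$, a cocycle in $(\hbar\mathfrak g[[\hbar]],D+\ad\alpha_0)$. The homotopy equivalence $\pr_\Pi$ of Appendix~\ref{appA} maps its $n$-th term to the element $c_0(D)$ for $\gamma_n$ and $\Pi$. By homogeneity and Theorem~\ref{main}, this element is
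\[
\hbar^n[\pi,X_n]=[\Pi,\hbar^{n-1}X_n],\qquad X_n\in\Gamma(T_M)[[\hbar]].
\]
Hence $\dot\alpha_0=(D+\ad\alpha_0)\xi$ for some $\xi\in\hbar\mathfrak g[[\hbar]]$.

The derivative $\Phi_t'$ of $\Phi_t$ at $\alpha_0$ intertwines $D+\ad\alpha_0$ with $D+\ad\alpha_t$. By the group law,
\[
\dot\alpha_t=\Phi'_t\dot\alpha_0=(D+\ad\alpha_t)\,\Phi'_t\xi .
\]
This equation integrates to a gauge equivalence between $\alpha_0$ and $\alpha_1$.

By~\cite{D11,Wil}, any two stable formality morphisms differ, up to homotopy, by composition with some $\exp\gamma$. Homotopic morphisms induce the same map on gauge classes. The second assertion therefore follows from the first, with $D=D^\flat$.
\end{proof}

The weights in Kontsevich's formula are rational combinations of normalized multiple zeta values~\cite{BPP}, while there is a stable formality morphism with rational weights~\cite{D13}. We obtain the following.

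\begin{Corollary}
There is a graph formula with rational weights which gives, for every $d$ and every smooth Poisson structure on $\mathbb R^d$, a star product equivalent to Kontsevich's.
\end{Corollary}

\appendix

\section{Families of differentials and the cochains $c_p$}\label{appA}

Let $G(R)$ be the group of automorphisms $Y\mapsto Y+O(Y^2)$ of $R[[Y]]$. Its elements are the exponentials of the vector fields of order at least two. We use Fedosov's homotopy $\delta^{-1}$, which raises the order in $Y$. It satisfies $\delta\delta^{-1}+\delta^{-1}\delta=1-\pr$, where $\pr$ sets all $Y^i$ and $\omega^i$ to zero.

\begin{Lemma}\label{torsor}
The group $G(R)$ acts simply transitively on Fedosov differentials.
\end{Lemma}

\begin{proof}
Let $\beta$ be the lowest term of $D'-D$, of order $m\ge1$ in $Y$. The equations $D^2=D'^2=0$ give $\delta\beta=0$. So $\beta=\delta\xi$ for a vector field $\xi$ of order $m+1$, and conjugation by $\exp(\pm\xi)$ removes $\beta$. This process converges. If $g$ commutes with $D$, then the lowest term of $\log g$ is annihilated by $\delta$, so it vanishes.
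\end{proof}

\begin{Lemma}\label{bary}
For $g_0,\dots,g_p\in G(R)$, there is a unique family $g_t$ in $G$, with coefficients polynomial in $t\in\Delta^p$, such that $\sum t_i\log(g_t^{-1}g_i)=0$. It is compatible with faces, with ring homomorphisms and with left multiplication. If all the $g_i$ preserve a bivector, or fix $Y^1$, then so does $g_t$.
\end{Lemma}

\begin{proof}
Start with $g_t=1$. If the sum $\xi=\sum t_i\log(g_t^{-1}g_i)$ has order $m$, then replacing $g_t$ by $g_t\exp\xi$ raises its order. This gives existence, and the same computation of the lowest term gives uniqueness. The compatibilities follow from uniqueness. The last assertion holds at each step of the iteration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cochains}]
Write the arguments as $g_i^{-1}D^\flat g_i$, and let $\Omega_\Delta$ be the polynomial forms on $\Delta^p$. Let $\mathfrak g$ be the Lie algebra of polyvector fields in $Y$ with coefficients in $\Omega_\Delta\otimes\Omega$. Put
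\[
D_t=g_t^{-1}(\dd_\Delta+D^\flat)g_t,\qquad\tau_t=g_t^{-1}\tau^\flat .
\]
By Lemma~\ref{bary}, these do not change if $D^\flat$ is replaced by another reference differential. The map $\tau_t\colon(\Omega_\Delta\otimes\wedge^\bullet T,\dd_\Delta)\to(\mathfrak g,D_t)$ is a morphism of dg Lie algebras.

In a frame we have $D_t=\dd_\Delta+\dd+\ad\Theta$ for a vector-valued one-form $\Theta$, and $\Theta+\tau_t\pi$ is a Maurer--Cartan element. Let $a_t$ be the part of $\Theta$ of order at least two. A constant or linear vector field cannot occupy a vertex of valence three or more, so $\gamma(\Theta+\tau_t\pi)=\gamma(a_t+\tau_t\pi)$. This element does not depend on the frame. By~\eqref{mc}, it is closed for $D_t+\ad\tau_t\pi$.

We now apply the perturbation lemma~\cite{Cr} twice. First perturb $-\delta$ to $D_t$. The series converge, because $D_t+\delta$ does not lower the order in $Y$, and the projection remains $\pr$. The new inclusion is $\tau_t$. Indeed, an element $w$ such that $w$ and $D_tw$ contain no $\omega^i$ is determined by $\pr w$, as one sees from its lowest term. We obtain a contraction $(\tau_t,\pr,H)$ with $H\tau_t=0$.

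Next add $\ad\tau_t\pi$. The series are now finite, because this operator raises the polyvector degree. Since it maps $\tau_tu$ to $\tau_t[\pi,u]$, the inclusion does not change. We obtain a homotopy inverse to it,
\[
\pr_\pi\colon\ (\mathfrak g,\,D_t+\ad\tau_t\pi)\to(\Omega_\Delta\otimes\wedge^\bullet T,\,\dd_\Delta+[\pi,-]),
\]
with $\pr_\pi\tau_t=1$. It is compatible with faces and with morphisms of pairs. Define
\[
c_p=\pm\int_{\Delta^p}\pr_\pi\gamma(a_t+\tau_t\pi).
\]
Take the plus sign for $p=0$. The other signs can be chosen so that Stokes' formula gives~(1).

Only finitely many Taylor coefficients and derivatives enter $c_p$. A term with $j$ copies of $a_t$ has degree $n-j$ in $\pi$ and polyvector degree $2-j$. It contributes to $c_p$ after $j-p$ applications of $\ad\tau_t\pi$. This proves (2).

For (3), take the first argument as the reference. Then all the $g_i$ preserve the constant bivector $\pi$, so $\tau_t\pi=\pi$. A constant bivector cannot occupy a vertex of valence three or more. Also $\gamma(a_t)=0$, since $n$ vector fields have fewer than $2n-2$ legs. So $c_p=0$.

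For (4), we have $a_t=0$ and $\gamma(\tau^\flat\pi)=\tau^\flat\gamma(\pi)$.

In (5), $a_t$ and $\tau_t\pi$ do not involve $\partial/\partial Y^1$, and all the operations above preserve this property. On such elements they commute with setting $Y^1=\omega^1=0$, which gives the assertion about products.
\end{proof}

\section{Recursive construction of Darboux coordinates}\label{appB}

We prove Lemma~\ref{pivot}. Let $\beta=\tau^\flat\pi$, an $F$-linear Poisson structure on $F[[Y]]$, and put $m_k=\Pf_{I_k}$. Number the coordinates for the moment so that $I_1=\{1,2\}$.

Following~\cite{Wei}, put $q=Y^1$, and let $p$ be the series with $\{q,p\}=m_1$ that vanishes at $Y^2=0$. The Hamiltonian fields of $q$ and $p$ commute and are transverse to $Y^1=Y^2=0$. So for $l\ge3$ there is a unique series $w^l$ that commutes with $q$ and $p$ and restricts to $Y^l$ there. In these coordinates
\[
\beta=m_1\,\partial_q\wedge\partial_p+\beta'(w).
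\]
At the origin $\dd q\wedge\dd p\wedge\dd w^J=\dd Y^1\wedge\dd Y^2\wedge\dd Y^J$. Hence the Pfaffian of $\beta'$ for $I_{k+1}\setminus I_1$ has constant term $\pm m_{k+1}/m_1$, and we can repeat the construction for $\beta'$. After $s$ steps the remainder is zero, because the Pfaffians of $\beta$ of size $2s+2$ vanish. Composing with the inverse of the linear part, we obtain coordinates $g(Y)=Y+O(Y^2)$ with constant brackets. Then $P^\sigma=g^{-1}D^\flat g$ is Darboux.

The construction commutes with field extensions, with rescaling $\beta$, and with rescaling the individual $Y^i$. It leaves unchanged any coordinate that is a Casimir. It also has the following property, for any subring $W\subset F$ containing $\mathbb Q$.
\begin{itemize}
\item[$(*)$] If, for each $k\le s$, all Pfaffians of $\beta$ of size $2k$ lie in $m_kW[[Y]]$, then $g$ has coefficients in~$W$.
\end{itemize}
Indeed, $\beta/m_1$ is then defined over $W$, and so is the change to $(q,p,w)$ together with its inverse. A Pfaffian of $\beta'$ of size $2k$, multiplied by $m_1$, is a $W[[Y]]$-linear combination of Pfaffians of $\beta$ of size $2k+2$. So $\beta'$ satisfies the same hypothesis, and we conclude by induction.

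To find a dominant sequence, apply the same elimination to the constant matrix $(\pi^{ij})$, always choosing an entry of largest absolute value. This puts the matrix in block diagonal form, with blocks of nonincreasing size, by a transformation that is invertible over the valuation ring. Then $m_k$ is the product of the first $k$ blocks, so it is a largest Pfaffian of size $2k$.

Part (1) is $(*)$ for $W=R[1/m_1\cdots m_s]$. For (2), extend the valued field so that it contains $\varpi$ with $|\varpi|=1/\theta$. Since $|\partial^\alpha f/\alpha!|\le\theta^{|\alpha|}|f|$, the hypothesis of $(*)$ holds in the coordinates $Y/\varpi$, with $W$ the valuation ring. This gives $|g^i_\alpha|\le\theta^{|\alpha|-1}$.

In (3), both $\pi$ and $D^\flat$ are defined on the span of $t\partial_1,\partial_2,\dots,\partial_d$. So $\beta$ has coefficients in $R$ both in the coordinates $Y$ and in the coordinates $Y^1/t,Y^2,\dots,Y^d$. The $m_k$ are the same units in both, because $1\notin I_s$. Applying $(*)$ twice with $W=R$ completes the proof.\qed

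\end{document}
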